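\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Uniform boundedness and Campana's conjecture]{The Uniform Boundedness Conjecture for rational functions and Campana's conjecture}
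\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Uniform Boundedness Conjecture of Morton and Silverman on $\PP^1$, for all rational maps and with a bound depending only on the degrees of the map and of the number field, follows from Campana's conjecture that integral points on a non-special variety are not Zariski dense. The hypothesis involves no height inequality, and is needed only over $\QQ$. It also yields Silverman's conjectural uniform bound for the number of integers in an orbit of a minimal rational map. Both results are deduced from a version of Siegel's theorem that is uniform in the set of bad primes.
\end{abstract}
\maketitle

\section{Introduction}

Two finiteness theorems govern the orbits in $\PP^1(K)$ of a rational function $f$ of degree $d\ge2$ over a number field $K$. By Northcott's theorem only finitely many orbits are finite, and by Silverman's theorem \cite{Si93} no orbit contains infinitely many integers unless the iterate $f^2$ is a polynomial. Each theorem is expected to hold uniformly in $f$. For the first, the precise statement is due to Morton and Silverman.

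\begin{conj}[Uniform Boundedness Conjecture \cite{MS94}]\label{conj:UBC}
The number of $K$-rational preperiodic points of a morphism $\PP^N\to\PP^N$ of degree $d\ge2$ over a number field $K$ is bounded in terms of $d$, $N$ and $[K:\QQ]$.
\end{conj}

The case $N=1$ contains Merel's theorem, and is open even for $z^2+c$ over $\QQ$. The unconditional bounds for general maps grow with the number of bad places \cite{Ben07,Yap}. Zhang \cite{Zhang} recently obtained an unconditional bound $B(d,K)$ for the maps $z^d+c$ with $d\ge4$. Looper \cite{Looper} obtained a bound $B(d,K)$ for all polynomials by assuming the $abcd$-conjecture, a height inequality that is a case of Vojta's conjecture. For function fields, see \cite{DP,JX,LY}.

For rational points on curves, Caporaso, Harris and Mazur \cite{CHM} discovered that no height inequality is needed: uniformity follows from Lang's conjecture that rational points on a variety of general type are not Zariski dense. We prove a dynamical counterpart of their theorem. The role of Lang's conjecture is played by Campana's extension of it to non-special varieties, and the conclusion is the whole of Conjecture \ref{conj:UBC} for $N=1$.

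\begin{thm}\label{thm:UBC}
Assume Campana's conjecture over $\QQ$ (Conjecture \ref{conj:Campana}). For all $d\ge2$ and $e\ge1$ there is a constant $B(d,e)$ such that, if $[K:\QQ]\le e$ and $f\in K(z)$ has degree $d$, then $f$ has at most $B(d,e)$ preperiodic points in $\PP^1(K)$.
\end{thm}

The uniform version of the second finiteness theorem is \cite[Conjecture 3.47]{ADS}. Since scaling the variable puts arbitrarily many integers into an orbit, it concerns maps whose resultant is minimal among their conjugates (see \S\ref{subsec:berk}). Silverman's conjecture is the case $K=\QQ$, $S=\emptyset$ of our second result.

\begin{thm}\label{thm:integral}
Assume Conjecture \ref{conj:Campana}. For all $d\ge2$ and $e\ge1$ there is a constant $C(d,e)$ such that the following holds. Let $[K:\QQ]\le e$, and let $S$ be a finite set of finite places of $K$. Suppose that $f\in K(z)$ has degree $d$, that $f$ is minimal at every finite place outside $S$, and that $f^2$ is not a polynomial. Then every forward orbit of $f$ in $\PP^1(K)$ contains at most $2^{|S|}C(d,e)$ elements of $\OO_{K,S}$.
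\end{thm}

Both theorems are conditional, and the constants are ineffective. We know of no implication in either direction between Conjecture \ref{conj:Campana} and the $abcd$-conjecture. Since heights play no part in our argument, it does not give the lower bound for canonical heights proved for polynomials in \cite{Looper}. Such a lower bound is the usual route to statements like Theorem \ref{thm:integral} \cite[Corollary 17]{HS}.

The proofs run as follows. From a long finite orbit we construct a set $\Delta\subset\PP^1(\overline K)$ of bounded size, and many points $x$ of the orbit such that $\Delta\cup\{x\}$ has good reduction wherever $\Delta$ does (\S\ref{sec:orbits}). Integers in an orbit give rise to similar sets. We thereby obtain many points of bounded degree on the moduli space $M_{0,|\Delta|+1}$ having exactly the same bad primes. The main step, Theorem \ref{thm:same}, bounds the number of such points independently of the primes. To prove it we consider $k$ of the points together. Each contributes a fixed amount of positivity to a log canonical bundle, whereas their common bad primes have to be paid for only once. We convert this observation into a statement about integral points by writing the relevant integers $u$ as $\alpha\beta^k$, where $\alpha$ divides the $k$-th power of the product $b$ of the bad primes. On the variety parametrizing these factorizations, $u$ vanishes to order divisible by $k$ away from $b=0$. This makes the variety non-special when $k$ is large.

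Considering many points at once is the idea of \cite{CHM}, which was extended to fields of bounded degree by Pacelli \cite{Pacelli} and to stably integral points by Abramovich \cite{Ab97}. Our points need not be stably integral, as they may approach $\Delta$ arbitrarily closely at the bad places. The condition they satisfy is of the kind described by Abramovich's firmaments \cite{Ab09} and by the $\vec\epsilon$-Campana points of \cite{AVA}. Auxiliary varieties that record factorizations into powers appear in \cite{Vojta,BJ}. The congruences behind \S\ref{sec:orbits} are those that produce dynamical units \cite{MS95,Troncoso}, and the use of preimages of $\infty$ goes back to \cite{Si93}.

We close by stating the Diophantine result from which both dynamical theorems are deduced. Good reduction of a finite set is defined in \S\ref{subsec:notation}. The point is that the bound does not depend on the number of bad places of $\Delta$.

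\begin{thm}[Uniform Siegel theorem]\label{thm:Siegel}
Assume Conjecture \ref{conj:Campana}. For all $r\ge3$ and $e\ge1$ there is a constant $B_0(r,e)$ such that the following holds. Let $[K:\QQ]\le e$, let $S$ be a finite set of finite places of $K$, and let $\Delta\subset\PP^1(\overline K)$ be a Galois-stable set of $r$ points. Then there are at most $2^{|S|}B_0(r,e)$ points $x\in\PP^1(K)\setminus\Delta$ such that $\Delta\cup\{x\}$ has good reduction at every place outside $S$ at which $\Delta$ has good reduction.
\end{thm}

\section{Background}

\subsection{Notation}\label{subsec:notation}
Throughout, $K$ is a number field and $\OO_{K,S}$ is its ring of $S$-integers. For each finite place $v$ we fix an embedding of $\overline K$ into the completed algebraic closure $\CC_v$ of $K_v$. The reduction of $x\in\PP^1(\CC_v)$ is written $\bar x$.

\begin{definition*}
A finite Galois-stable set $\Delta\subset\PP^1(\overline K)$ with $|\Delta|\ge3$ has \emph{good reduction} at $v$ if, for some $\gamma\in\PGL_2(K_v)$, the points of $\gamma(\Delta)$ have distinct reductions. A point $x\in\PP^1(K)\setminus\Delta$ is \emph{$\Delta$-integral} if $\Delta\cup\{x\}$ has good reduction at every place where $\Delta$ does.
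\end{definition*}

A \emph{pair} $(X,D)$ is a smooth projective integral $\QQ$-scheme $X$ with a reduced simple normal crossings divisor $D$. A \emph{model} of a $\QQ$-variety $U$ is a separated scheme of finite type over some ring $\ZZ[1/M]$ with generic fibre $U$. Any two models agree after inverting finitely many primes.

\subsection{Campana's conjecture}
Let $Z$ be a smooth geometrically irreducible quasi-projective variety over $\QQ$, and write $Z=\overline Z\setminus\partial$ for a pair $(\overline Z,\partial)$. By the Bogomolov--Sommese theorem, an invertible subsheaf of $\Omega^n_{\overline Z}(\log\partial)$ has Iitaka dimension at most $n$. If $n\ge1$ and equality holds, it is called a \emph{Bogomolov sheaf} of $Z$. The variety $Z$ is \emph{special} if it has no Bogomolov sheaf over $\overline\QQ$.

Campana conjectured that the special varieties are exactly those with potentially dense integral points. See \cite[Conjecture 9.20]{Ca04} for the projective case, and \cite[\S13]{Ca11} and \cite[\S5]{BJ} for the general one. We use only the following part of this statement.

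\begin{conj}[Campana]\label{conj:Campana}
If $Z/\QQ$ has a Bogomolov sheaf and $\mathcal Z$ is a model of $Z$ over $\ZZ[1/M]$, then $\mathcal Z(\ZZ[1/M])$ is not Zariski dense in $Z$.
\end{conj}

The case $n=\dim Z$ is the Lang--Vojta conjecture over $\QQ$. The relations between conjectures of this type and Vojta's height inequality are discussed in \cite[\S3]{AVA} and \cite[\S5]{BJ}.

\subsection{Orders of differential forms}\label{subsec:forms}
Let $F$ be a finitely generated extension of $\QQ$. A \emph{divisorial valuation} $\nu:F^\times\to\ZZ$ is the order of vanishing along a prime divisor of a smooth variety with function field $F$. Let $\OO_\nu$ be its valuation ring and $\varpi$ a uniformizer. Consider the lattices
\[
\Omega_\nu=\Omega^1_{\OO_\nu/\QQ},\qquad \Omega_\nu^{\log}=\Omega_\nu+\OO_\nu\,d\varpi/\varpi
\]
in $\Omega^1_{F/\QQ}$. The second contains $dz/z$ for every $z\in F^\times$. For $0\ne\omega\in\Omega^n_{F/\QQ}$, let $\ord_\nu(\omega)$ be the largest $j$ with $\omega\in\varpi^j\bigwedge^n\Omega_\nu$. Define $\ord^{\log}_\nu(\omega)$ in the same way using $\Omega^{\log}_\nu$. For $\eta=h\omega^{\otimes\mu}$ with $h\in F^\times$, put $\ord_\nu(\eta)=\nu(h)+\mu\ord_\nu(\omega)$, and likewise for $\ord_\nu^{\log}$. Since $\varpi\bigwedge^n\Omega_\nu^{\log}\subseteq\bigwedge^n\Omega_\nu$,
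\begin{equation}\label{eqn:orders}
\ord_\nu(\eta)\ge\ord_\nu^{\log}(\eta)-\mu.
\end{equation}

Let $w$ be a $\QQ$-valued extension of $\nu$ to a finite extension of $F$. As the residue characteristic is zero, $\Omega_w^{\log}=\Omega_\nu^{\log}\otimes\OO_w$. If $w$ is unramified over $\nu$, then also $\Omega_w=\Omega_\nu\otimes\OO_w$.

\subsection{Non-archimedean dynamics}\label{subsec:berk}
We refer to \cite{Ben19} for the Berkovich projective line over $\CC_v$. Write $\zeta_G$ for the Gauss point and $\rho$ for the path metric. A \emph{residue disk} at a type II point $\zeta$ is a connected component of the complement of $\zeta$. We say that $\zeta$ \emph{separates} a subset of $\PP^1(\CC_v)$ if each residue disk at $\zeta$ contains at most one of its points. Three distinct points are separated by a unique $\zeta$, their \emph{center}.

Let $f\in\CC_v(z)$ have degree $d\ge2$. It is \emph{totally ramified} at a type II point $\zeta$ if its local degree there is $d$. Equivalently, $f$ has good reduction once coordinates on the source and target are chosen to make $\zeta$ and $f(\zeta)$ the Gauss points. In this case $f^{-1}(f(\zeta))=\{\zeta\}$, and $f$ maps each residue disk at $\zeta$ onto a residue disk at $f(\zeta)$. The following facts are standard.

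\begin{lem}\label{lem:segment}
\textup{(a)} Suppose that $f$ is totally ramified at $\zeta\ne\zeta'$. Then $f$ maps $[\zeta,\zeta']$ bijectively onto $[f(\zeta),f(\zeta')]$, multiplying distances by $d$. The residue disk at $\zeta$ containing $\zeta'$ is the full preimage of the residue disk at $f(\zeta)$ containing $f(\zeta')$.

\textup{(b)} If the residue characteristic exceeds $d$, then any finite set of type II points at which $f$ is totally ramified lies on a segment.
\end{lem}

\begin{proof}
The points $f(\zeta)$ and $f(\zeta')$ are distinct. Choose coordinates in which $\zeta,\zeta'$ correspond to disks about $0$ of radii $r<r'$, and their images to disks about $0$ of radii $s<s'$. The residue disk $|z|>r$ maps onto $|z|>s$, so all zeros of $f$ lie in $|z|\le r$. Similarly, all poles lie in $|z|\ge r'$. Hence $f(z)=cz^d(1+\epsilon(z))$ with $|\epsilon|<1$ on $r<|z|<r'$, and (a) follows.

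Suppose that three totally ramified points do not lie on a segment. At the branch point between them, the formula just obtained shows that the reduction of $f$ has degree $d$ and is totally ramified in three directions. In residue characteristic greater than $d$, this contradicts the Riemann--Hurwitz formula.
\end{proof}

For $\zeta=\gamma(\zeta_G)$ with $\gamma\in\PGL_2(\CC_v)$, write $\gamma^{-1}f\gamma=[F_1:F_2]$, where the largest coefficient of the two forms has absolute value $1$. Put $\res_f(\zeta)=-\log|\mathrm{Res}(F_1,F_2)|_v$. This function is nonnegative, and vanishes exactly at the totally ramified fixed points. It is convex along segments \cite[Theorem 1.1]{Rumely}. If $f$ is totally ramified at $\zeta$, then
\begin{equation}\label{eqn:res}
\res_f(\zeta)=d\,\rho(\zeta,f(\zeta)).
\end{equation}
Indeed, we may assume that $\zeta=\zeta_G$ and that $f(\zeta)$ is the disk about $0$ of radius $|c|\le1$. Then $f=[cF_1:F_2]$ with $F_1,F_2$ integral and $\mathrm{Res}(F_1,F_2)$ a unit.

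A map $f\in K(z)$ is \emph{minimal at $v$} if $\res_f(\zeta_G)\le\res_f(\gamma(\zeta_G))$ for all $\gamma\in\PGL_2(K_v)$. A map over $\QQ$ that is affine minimal in the sense of \cite{ADS} is minimal at every prime $p$. This is because the substitutions $z\mapsto p^jz+b$, with $j\in\ZZ$ and $b\in\ZZ[1/p]$, reach every point of $\PGL_2(\QQ_p)\zeta_G$ and do not change the resultant at other primes.

\section{Points with the same bad primes}\label{sec:same}

In this section we prove Theorem \ref{thm:same}. This is the only place where Campana's conjecture is applied.

\begin{definition*}
Let $(X,D)$ be a pair with an embedding $X\subseteq\PP^m$, and let $U=X\setminus D$. We say that $\Omega^1_X(\log D)$ is \emph{ample on $U$} if, for some $t\ge1$, the global sections of $\Sym^t\Omega^1_X(\log D)\otimes\OO(-1)$ have no common zero among the nonzero tangent vectors of $U_{\overline\QQ}$.

Given a model $\mathcal U$ of $U$ over $\ZZ[1/M]$ and a point $y\in U(\overline\QQ)$, let $\Bad(y)$ be the set of primes $p\nmid M$ such that $p$ ramifies in $\QQ(y)$, or $y$ is not an integral point of $\mathcal U$ at some place above $p$.
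\end{definition*}

\begin{thm}\label{thm:same}
Assume Conjecture \ref{conj:Campana}, and suppose that $\Omega^1_X(\log D)$ is ample on $U$. For each $e\ge1$ there is a constant $B_1(\mathcal U,e)$ such that, for every finite set $P$ of primes,
\[
\#\{y\in U(\overline\QQ):[\QQ(y):\QQ]\le e,\ \Bad(y)=P\}\le B_1(\mathcal U,e).
\]
\end{thm}

The geometric input is the following lemma, which takes the place of a fibered power theorem. It matters that $t$ does not depend on the number of factors.

\begin{lem}\label{lem:resultant}
Let $(X,D)$ and $t$ be as in the definition. Let $(Y,D_Y)$ be a pair of dimension $n\ge1$, and let $\pi_1,\dots,\pi_s:Y\to X$ be morphisms with $\pi_i^{-1}(D)\subseteq D_Y$, such that $(\pi_1,\dots,\pi_s)$ is generically finite onto its image. Put
\[
n_i=\dim(\pi_1,\dots,\pi_i)(Y)-\dim(\pi_1,\dots,\pi_{i-1})(Y).
\]
Then $t(K_Y+D_Y)-\sum_in_i\pi_i^*\OO(1)$ is $\QQ$-linearly equivalent to an effective divisor.
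\end{lem}

\begin{proof}
Let $T_0$ be the tangent space of $Y$ at a general $\overline\QQ$-point, and let $T_i\subseteq T_0$ be the common kernel of $d\pi_1,\dots,d\pi_i$. By generic smoothness, $T_s=0$ and $\dim T_{i-1}/T_i=n_i$. The map $d\pi_i$ embeds $T_{i-1}/T_i$ in a tangent space of $U$. Therefore $n_i$ general sections of $\Sym^t\Omega^1_X(\log D)\otimes\OO(-1)$, which we may take to be defined over $\QQ$, have no nontrivial common zero on $T_{i-1}/T_i$.

Pull these sections back by $\pi_i$, for every $i$. We obtain $n$ twisted logarithmic symmetric differentials on $Y$. They have no nontrivial common zero on $T_0$, since each nonzero vector lies in some $T_{i-1}\setminus T_i$. Their resultant is thus nonzero. The resultant of $n$ forms of degree $t$ in $n$ variables has degree $t^{n-1}$ in each form, and a linear substitution multiplies it by the $t^n$-th power of the determinant. Hence it is a global section of
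\[
t^n(K_Y+D_Y)-t^{n-1}\sum_in_i\pi_i^*\OO(1).\qedhere
\]
\end{proof}

Next we put Campana's conjecture into the form in which it will be used. Let $R=\ZZ[1/M]$, and fix a nonprincipal ultrafilter on the positive integers. The phrase ``almost all $j$'' refers to this ultrafilter. Let $\bR\subset\bQ$ be the ultrapowers of $R$ and $\QQ$, so that $\bQ$ is the fraction field of $\bR$. Let $\overline\bQ$ be the algebraic closure of $\bQ$ in the ultrapower of $\overline\QQ$.

\begin{lem}\label{lem:Campana}
Assume Conjecture \ref{conj:Campana}. Let $A\subset\bR$ be a finitely generated $R$-algebra with fraction field $F$. Let $n,\mu\ge1$, let $0\ne\omega\in\Omega^n_{F/\QQ}$, and let $\eta_0,\dots,\eta_n\in F^\times\omega^{\otimes\mu}$. Suppose that for each $l$,
\begin{enumerate}
\item[(i)] $\ord_\nu^{\log}(\eta_l)\ge0$ for every divisorial valuation $\nu$ of $F$;
\item[(ii)] $\ord_\nu(\eta_l)\ge0$ for every divisorial valuation $\nu$ of $F$ that is nonnegative on $A$.
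\end{enumerate}
Then $\eta_1/\eta_0,\dots,\eta_n/\eta_0$ are algebraically dependent over $\QQ$.
\end{lem}

\begin{proof}
Since $A$ is finitely presented, its inclusion in $\bR$ is represented by homomorphisms $A\to R$, defined for almost all $j$. A nonzero element of $A$ has nonzero image under almost all of them. Thus the $R$-points of $\operatorname{Spec}A$ are Zariski dense.

Let $Z\to\operatorname{Spec}(A\otimes\QQ)$ be a projective resolution of singularities. After inverting finitely many primes it extends to a proper morphism of models. The points in the open set over which it is an isomorphism lift to $Z$, and the lifts are integral by properness. So $Z$ has a model with Zariski dense integral points. In particular $Z$ has a rational point, and is geometrically irreducible.

Write $Z=\overline Z\setminus\partial$ for a pair $(\overline Z,\partial)$. Let $\mathcal L\subseteq\Omega^n_{\overline Z}(\log\partial)$ be the saturated subsheaf generically spanned by $\omega$. It is reflexive of rank one, hence invertible. Each $\eta_l$ is a rational section of $\mathcal L^{\otimes\mu}$. It is regular along the components of $\partial$ by (i), and along the prime divisors of $Z$ by (ii), so it is a global section. If the ratios were algebraically independent, $\mathcal L$ would be a Bogomolov sheaf, contrary to Conjecture \ref{conj:Campana}.
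\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:same}]
Suppose the theorem is false. After decreasing $e$ if necessary, there are sets of primes $P_j$ and finite sets $T_j\subset U(\overline\QQ)$ with $|T_j|\to\infty$, such that every $y\in T_j$ has degree exactly $e$ and $\Bad(y)=P_j$. This situation persists when more primes are inverted.

Choose forms $\Phi_1,\dots,\Phi_s\in\ZZ[x_0,\dots,x_m]$ of a common degree $a\ge1$ whose common zero set on $X$ is $D$. We may assume that $e!$ divides $M$, and that $\mathcal U$ is the complement of $\{\Phi_1=\dots=\Phi_s=0\}$ in the closure of $X$ in $\PP^m_R$. Let $b\in\bR$ be the class of the sequence $\prod_{p\in P_j}p$, and put
\[
\theta=a+2(e-1),\qquad k=2te\theta.
\]

\textbf{Step 1: choice of $k$ points.} The ultraproduct of the $T_j$ is an uncountable subset of $U(\overline\bQ)$, and each of its points has degree $e$ over $\bQ$. We choose points $y_1,\dots,y_k$ from it successively, writing $y_{i1},\dots,y_{ie}$ for the conjugates of $y_i$ over $\bQ$. Only countably many points are algebraic over a given finitely generated field. So we can arrange that $y_i$ is not algebraic over
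\[
\QQ(y_{i'\sigma}:i'<i,\ 1\le\sigma\le e).
\]
This field is stable under $\Gal(\overline\bQ/\bQ)$, so no conjugate $y_{i\sigma}$ is algebraic over it either.

Fix homogeneous coordinates of $y_i$, one of which is $1$, and use the conjugate coordinates for the $y_{i\sigma}$. Let $E_0$ be the field generated over $\QQ$ by all the $y_{i\sigma}$, and let $n\ge k$ be its transcendence degree. The finite group $G=\Gal(\bQ E_0/\bQ)$ acts faithfully on $E_0$, with fixed field $F_0=E_0\cap\bQ$.

\textbf{Step 2: pluricanonical forms.} For each $i$ choose a form $\Phi$ among $\Phi_1,\dots,\Phi_s$, and linear forms $\lambda,\lambda'$ with integer coefficients, such that
\[
\Theta_i(z_1,\dots,z_e)=\prod_\sigma\Phi(z_\sigma)\prod_{\sigma\ne\tau}\bigl(\lambda(z_\sigma)\lambda'(z_\tau)-\lambda(z_\tau)\lambda'(z_\sigma)\bigr)
\]
is nonzero at $(y_{i1},\dots,y_{ie})$. This is possible because these are distinct points of $U$. The second product runs over ordered pairs, so $\Theta_i$ is symmetric and has degree $\theta$ in each $z_\sigma$.

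Let $Y$ be a resolution of the Zariski closure over $\QQ$ of the point $(y_{i\sigma})\in X^{ke}$. Its function field is $E_0$. Let $\pi_{i\sigma}:Y\to X$ be the projections, and choose $Y$ so that $D_Y=\bigcup\pi_{i\sigma}^{-1}(D)$ has simple normal crossings. Put $H_{i\sigma}=\pi_{i\sigma}^*\OO(1)$. These classes are base point free, and their sum $H$ is big. Let $V_i$ be the effective divisor on $Y$ cut out by $\Theta_i(\pi_{i1},\dots,\pi_{ie})$. Then
\[
V:=V_1+\dots+V_k\sim\theta H.
\]

Fix $\sigma$, and apply Lemma \ref{lem:resultant} to an ordering of the projections that begins with $\pi_{1\sigma},\dots,\pi_{k\sigma}$. By Step 1, each of these $k$ projections raises the dimension of the image. So $t(K_Y+D_Y)-\sum_iH_{i\sigma}$ is $\QQ$-effective. Averaging over $\sigma$ shows that $K_Y+D_Y-H/(te)$ is $\QQ$-effective. Since $V/k\sim_\QQ H/(2te)$, we conclude that
\[
K_Y+D_Y-\tfrac1kV\quad\text{is big.}
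\]

Let $g_1,\dots,g_n$ be a transcendence basis of $F_0$. Put $g_0=1$ and $\omega=dg_1\wedge\dots\wedge dg_n$. A suitable multiple of a big class remains effective after subtracting the polar divisors of all the $g_l$. Hence there are a positive multiple $\mu$ of $k$ and an element $h\in E_0^\times$ such that
\begin{equation}\label{eqn:sections}
hg_l\,\omega^{\otimes\mu}\in H^0\bigl(Y,\mu(K_Y+D_Y)-\tfrac\mu kV\bigr)\qquad(0\le l\le n).
\end{equation}

\textbf{Step 3: the ring $A$.} A nonzero polynomial over $\bQ$ has a \emph{content}: an element of $\bQ^\times$ such that the coefficients, once divided by it, lie in $\bR$ and generate the unit ideal. Let $c_i$ and $c_i'$ be contents of
\[
\prod_\sigma\Bigl(\sum_{l=0}^mx_l(y_{i\sigma})W_l\Bigr)\qquad\text{and}\qquad\prod_\sigma\Bigl(\sum_{l=1}^s\Phi_l(y_{i\sigma})W_l\Bigr),
\]
where the $W_l$ are indeterminates. For each of these polynomials, fix an expression of $1$ as an $\bR$-linear combination of the divided coefficients. Let $\mathcal C\subset\bR$ be the finite set consisting of all the divided coefficients and all the multipliers in these expressions. Define
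\[
u_i=c_i'/c_i^{\,a},\qquad q_i=\Theta_i(y_{i1},\dots,y_{ie})/c_i^{\,\theta}.
\]

Let $w$ be a valuation that is nonnegative on $\mathcal C$. Let $\tilde y_{i\sigma}$ be the coordinate vector of $y_{i\sigma}$, rescaled so that the least valuation of a coordinate is $0$. Gauss's lemma gives
\begin{equation}\label{eqn:Gauss}
w(u_i)=\sum_\sigma\min_lw(\Phi_l(\tilde y_{i\sigma})),\qquad w(q_i)=w(\Theta_i(\tilde y_{i1},\dots,\tilde y_{ie})).
\end{equation}
For almost all $j$, the same formulas hold for the $j$-th components and all valuations $w$ of $\overline\QQ$ above primes $p\nmid M$. We first use them in this way.

They show that $u_i,q_i\in\bR$ and $u_i\mid q_i$. They also show that a prime $p\nmid M$ divides the $j$-th component of $u_i$ exactly when the $j$-th component of $y_i$ is non-integral at a place above $p$. In particular such a prime lies in $P_j$. If instead $p$ ramifies in the field of that point, then inertia moves one of its conjugates to another one with the same reduction, so a factor of $\Theta_i$ has positive valuation. Thus every prime of $P_j$ divides the $j$-th component of $q_i$.

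Let $\delta_i\in\bR$ be the class of the discriminants of the number fields generated by the components of $y_i$. Ramification at $p\nmid M$ is tame and occurs only for $p\in P_j$, so $\delta_i\mid b^e$. Finally, factor each component of $u_i$ as a $k$-th-power-free element times a $k$-th power. We obtain $\alpha_i,\beta_i\in\bR$, and altogether the following relations in $\bR$:
\begin{equation}\label{eqn:relations}
u_i\mid q_i,\qquad b\mid q_i,\qquad\delta_i\mid b^e,\qquad u_i=\alpha_i\beta_i^k,\qquad\alpha_i\mid b^k.
\end{equation}

Choose integral bases, beginning with $1$, of the number fields just mentioned. They give a basis $\mathcal B_i$ of $\bQ(y_i)$ over $\bQ$, with structure constants in $\bR$ and discriminant $\delta_i$. Let $A\subset\bR$ be a finitely generated $R$-algebra containing $\mathcal C$, these structure constants, the elements appearing in \eqref{eqn:relations}, and the quotients in the divisibilities \eqref{eqn:relations}. Enlarge it so that its fraction field $F$ contains $F_0$, as well as the coefficients expressing the coordinates of each $y_i$ in the basis $\mathcal B_i$. As $F_0\subseteq F\subset\bQ$, the field $E=FE_0$ is Galois over $F$ with group $G$.

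A valuation $w$ of $E$ that is trivial on $\QQ$ has a center on $Y$. We write $w(V)$ for the valuation of a local equation of $V$ at this center.

\medskip
\textbf{Claim.} Let $\nu$ be a divisorial valuation of $F$ that is nonnegative on $A$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $w(V)\ge k$ for every extension $w$ of $\nu$ to $E$;
\item[(b)] $\nu$ is unramified in $E$, and every extension $w$ has its center outside $D_Y$.
\end{enumerate}

By \eqref{eqn:Gauss}, $w(V)=\sum_{i=1}^k\nu(q_i)$ for every $w$. Suppose this sum is less than $k$. Since $b$ divides every $q_i$ in $A$, we have $\nu(b)=0$. By \eqref{eqn:relations}, it follows that $\nu(\alpha_i)=\nu(\delta_i)=0$. So $\nu(u_i)$ is a multiple of $k$ with $0\le\nu(u_i)\le\nu(q_i)<k$, and hence $\nu(u_i)=0$. By \eqref{eqn:Gauss}, the center of $w$ lies outside $D_Y$. Moreover, the $\OO_\nu$-span of $\mathcal B_i$ is a finite free algebra with unit discriminant, and its fraction field contains $F(y_i)$. Thus $\nu$ is unramified in each $F(y_i)$, and therefore in the compositum $E$ of their conjugates. This proves the claim.

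\medskip
\textbf{Step 4: conclusion.} For $0\le l\le n$, consider the forms over $F$
\[
\eta_l=N_{E/F}(hg_l)\,\omega^{\otimes\mu|G|}.
\]
The ratios $\eta_l/\eta_0=g_l^{|G|}$ for $1\le l\le n$ are algebraically independent. We reach a contradiction by verifying (i) and (ii) of Lemma \ref{lem:Campana}.

Let $\nu$ be any divisorial valuation of $F$, and let $w$ extend it to $E$. At the center of $w$, the line bundle $K_Y+D_Y$ is generated by a wedge product of forms $dz$ and $dz/z$ with $z\in\OO_w$. This generator lies in $\bigwedge^n\Omega_w^{\log}$. By \eqref{eqn:sections} and \S\ref{subsec:forms},
\begin{equation}\label{eqn:key}
w(hg_l)+\mu\ord_\nu^{\log}(\omega)\ge\frac\mu k\,w(V)\ge0.
\end{equation}
Summing over the extensions $w\circ\gamma$, for $\gamma\in G$, gives $\ord_\nu^{\log}(\eta_l)\ge0$. This is (i).

Now suppose that $\nu$ is nonnegative on $A$. In case (a) of the claim, the same sum gives $\ord_\nu^{\log}(\eta_l)\ge\mu|G|$, so $\ord_\nu(\eta_l)\ge0$ by \eqref{eqn:orders}. In case (b), the local generator lies in $\bigwedge^n\Omega_w$, and $\Omega_w=\Omega_\nu\otimes\OO_w$. Hence $w(hg_l)+\mu\ord_\nu(\omega)\ge0$ for every $w$, and summing again gives $\ord_\nu(\eta_l)\ge0$. This is (ii).
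\end{proof}

\section{Integral points on the projective line}

We apply Theorem \ref{thm:same} to the space $M_{0,r+1}$ of ordered $(r+1)$-tuples of distinct points of $\PP^1$ modulo $\PGL_2$, where $r\ge3$. Write its points as $(z_1,\dots,z_r,\infty)$ with $z_1=0$ and $z_2=1$. We use the model over $\ZZ$ obtained by inverting all the $z_i-z_j$. A tuple is integral at a place exactly when some type II point separates it.

\begin{lem}\label{lem:ample}
Let $(X,D)$ be a pair with $X\subseteq\PP^m$ and $X\setminus D=M_{0,r+1}$. Then $\Omega^1_X(\log D)$ is ample on $M_{0,r+1}$.
\end{lem}

\begin{proof}
We may work over $\overline\QQ$. The forms $\omega_{ij}=d\log(z_i-z_j)$ are global sections of $\Omega^1_X(\log D)$. Let $\xi=(\xi_1,\dots,\xi_r)$ be a nonzero tangent vector at $z$, so that $\xi_1=\xi_2=0$. Then $\omega_{ij}(\xi)$ is the slope of the line joining $Q_i=(z_i,\xi_i)$ to $Q_j$ in the affine plane.

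These slopes determine $(z,\xi)$. Indeed, $Q_i$ is off the horizontal axis exactly when the slope of $Q_1Q_i$ is nonzero, and it is then the intersection of two known lines through $Q_1$ and $Q_2$. There is at least one such $Q_i$. Each remaining point is the intersection of the axis with a known line through $Q_i$.

Let $\pi:\Pi\to X$ be the bundle of lines in $T_X(-\log D)$, let $L=\OO_\Pi(1)$, and let $\Pi^\circ=\pi^{-1}(M_{0,r+1})$. We have shown that the $\omega_{ij}$, viewed as sections of $L$, define an injective morphism $\varphi$ from $\Pi^\circ$ to a projective space. Take a smooth projective modification $\Pi'\to\Pi$, isomorphic over $\Pi^\circ$, to which $\varphi$ extends. Let $\psi:\Pi'\to\Pi''$ be the part of its Stein factorization with connected fibres.

Fix $\xi\in\Pi^\circ$. Let $J\subset\Pi'$ be the pullback of a hyperplane section of $X$ that misses $\pi(\xi)$. The point $\xi$ is isolated in its fibre under $\varphi$, so it is a whole fibre of $\psi$. Thus $\psi(\xi)\notin\psi(J)$. The pullback of $\OO(1)$ to $\Pi''$ is ample, so some power of it, say the $t$-th, has a section that vanishes on the scheme-theoretic image of $J$ but not at $\psi(\xi)$. Now $\varphi^*\OO(1)$ is a subsheaf of the pullback of $L$, with equality over $\Pi^\circ$. We therefore obtain an element of
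\[
H^0(\Pi,L^{\otimes t}\otimes\pi^*\OO(-1))=H^0(X,\Sym^t\Omega^1_X(\log D)\otimes\OO(-1))
\]
that does not vanish at $\xi$. Since $L$ has no base points on $\Pi^\circ$, the base loci of these systems in $\Pi^\circ$ decrease as $t$ grows. By noetherianity, one $t$ works for all $\xi$.
\end{proof}

\begin{rmk}
For $M_{0,4}$ and $e=1$, Theorem \ref{thm:same} says that the number of triples of coprime positive integers $a+b=c$ with a prescribed value of $\mathrm{rad}(abc)$ is bounded by an absolute constant.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:Siegel}]
At most $r^3$ M\"obius transformations preserve $\Delta$. We discard the at most $2r^3$ points $x$ that are fixed by a nontrivial one. Order $\Delta$, and let $L=K(\Delta)$, which has degree at most $e'=e\cdot r!$ over $\QQ$. Each remaining point $x$ gives a point $y_x=(\Delta,x)\in M_{0,r+1}(L)$, and $x\mapsto y_x$ is injective. Let $P_0$ be the set of rational primes lying below a place of bad reduction for $\Delta$.

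We claim that $P_0\subseteq\Bad(y_x)$. Let $p\notin\Bad(y_x)$, and let $v\mid p$ be a place of $K$. An element $\tau$ of the inertia group at $v$ fixes $y_x$. So $\tau$ agrees on $\Delta\cup\{x\}$ with a M\"obius transformation. This transformation preserves $\Delta$ and fixes $x$, so it is the identity. The points of $\Delta$ are therefore defined over a finite unramified extension $K'/K_v$. Since $y_x$ is integral above $p$, a unique type II point $\zeta$ separates $\Delta$. Being the center of three points of $\Delta$, it is a vertex of the Bruhat--Tits tree of $\PGL_2(K')$. By uniqueness it is fixed by $\Gal(K'/K_v)$. A Galois-stable lattice descends along an unramified extension, so $\zeta\in\PGL_2(K_v)\zeta_G$. Thus $\Delta$ has good reduction at $v$, which proves the claim.

If $p\notin P_0$ and $p$ lies below no place of $S$, then $y_x$ is integral above $p$ by the hypothesis on $x$. Such a $p$ belongs to $\Bad(y_x)$ exactly when it ramifies in $\QQ(y_x)$. Hence $\Bad(y_x)$ is determined by the subfield $\QQ(y_x)$ of $L$, together with a subset of the primes below $S$. The field $L$ has at most $2^{e'}$ subfields. By Theorem \ref{thm:same} and Lemma \ref{lem:ample}, the number of points $x$ is at most
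\[
2r^3+2^{|S|+e'}B_1(M_{0,r+1},e').\qedhere
\]
\end{proof}

\section{Reductions of orbits}\label{sec:orbits}

The results of this section are unconditional. Let $f\in K(z)$ have degree $d\ge2$. We construct sets $\Delta$ whose good reduction controls the reduction of many points in an orbit of $f$. The first lemma allows a finite set to detect good reduction of a map.

\begin{lem}\label{lem:three}
Let $g\in\CC_v(z)$ have degree at least $2$, and let $\Lambda\subset\PP^1(\CC_v)$ consist of three points. If $\zeta$ separates the set $g^{-1}(\Lambda)$, then $g$ is totally ramified at $\zeta$, and $g(\zeta)$ is the center of $\Lambda$.
\end{lem}

\begin{proof}
Choose coordinates on the source and target so that $\zeta=\zeta_G$ and $\Lambda=\{0,1,\infty\}$. Write $g=[cF_1:F_2]$, where $F_1,F_2$ are coprime products of primitive linear forms. No zero of $g$ is congruent to a pole, so $F_1$ and $F_2$ have coprime reductions. A point of $g^{-1}(1)$ is congruent to no zero or pole, so $F_1$ and $F_2$ take unit values at its primitive coordinates. Hence $c$ is a unit, and $g$ has good reduction.
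\end{proof}

The map $f^2$ has at most $4d-4$ critical values. For $y\in\PP^1(K)$ not among them, put
\[
\Gamma(y)=f^{-2}(y)\cup f^{-3}(y).
\]
This Galois-stable set has at most $d^2+d^3$ points. It contains $\Lambda\cup f^{-1}(\Lambda)$, where $\Lambda$ consists of any three of the $d^2$ points of $f^{-2}(y)$. By Lemma \ref{lem:three},
\begin{equation}\label{eqn:detect}
\text{$f$ has good reduction in any coordinate in which $\Gamma(y)$ reduces injectively.}
\end{equation}

\begin{prop}\label{prop:cycle}
Suppose that $f$ has a cycle of length $n>4d-4$ in $\PP^1(K)$, and let $q$ be the largest prime power dividing $n$. Then there is a Galois-stable set $\Delta$ with $3\le|\Delta|\le d^3+d^2+1$ such that at least $q/4$ points of the cycle are $\Delta$-integral.
\end{prop}

\begin{proof}
Choose a point $y$ of the cycle that is not a critical value of $f^2$, and put $\Delta=\{y\}\cup\Gamma(y)$. Let
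\[
J=\{0\le j<n:\ \gcd(j+i,n)\le2\ \text{ for }i=0,2,3\}.
\]
Membership in $J$ is ensured by requiring $j\not\equiv0,-2,-3\pmod p$ for each odd prime $p\mid n$, and $j\equiv3\pmod4$ if $4\mid n$. Modulo each prime power exactly dividing $n$, at least a quarter of the classes satisfy these requirements. For $p=3$, note that only two classes are excluded. The Chinese remainder theorem gives $|J|\ge q/4$.

Let $v$ be a place of good reduction for $\Delta$, and use a coordinate over $K_v$ in which $\Delta$ reduces injectively. By \eqref{eqn:detect}, $f$ has good reduction. Let $n_v$ be the period of $\bar y$, which divides $n$. The points $y$ and $f^{n-2}(y)$ are distinct elements of $\Delta$, so $n_v\nmid n-2$. Therefore $n_v>2$.

Let $j\in J$, and suppose that $f^j(y)$ is congruent to a point of $\Delta$. Then $f^{j+i}(y)$ is congruent to $y$ for some $i\in\{0,2,3\}$. So $n_v$ divides $\gcd(j+i,n)\le2$, a contradiction. Since places of good reduction exist, this also shows that $f^j(y)\notin\Delta$. Thus $f^j(y)$ is $\Delta$-integral for every $j\in J$.
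\end{proof}

\begin{prop}\label{prop:tail}
Let $x_0\in\PP^1(K)$ be preperiodic, put $x_i=f^i(x_0)$, and let $m$ be least such that $x_m$ is periodic. If $m>4d$, there is a Galois-stable set $\Delta$ with $3\le|\Delta|\le d^3+d^2+2$ such that at least $m-4d$ points of the orbit are $\Delta$-integral.
\end{prop}

\begin{proof}
Choose $l$ with $m-4d+3\le l\le m-1$ such that $x_l$ is not a critical value of $f^2$. Let $x'$ be the periodic preimage of $x_m$, and put
\[
\Delta=\{x_{m-1},x'\}\cup\Gamma(x_l).
\]
At a place of good reduction for $\Delta$, use a coordinate in which $\Delta$ reduces injectively. By \eqref{eqn:detect}, $f$ has good reduction. The points $\bar x_{m-1}$ and $\bar x'$ are distinct and have the same image, and $\bar x'$ is periodic. A map is injective on its periodic points, so $\bar x_{m-1}$ is not periodic. Consequently $\bar x_0,\dots,\bar x_{m-1}$ are non-periodic and pairwise distinct.

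Let $0\le i<l-3$. Then $x_i$ is congruent to neither $x_{m-1}$ nor $x'$. It is not congruent to a point of $\Gamma(x_l)$ either, since neither $x_{i+2}$ nor $x_{i+3}$ is congruent to $x_l$. So $x_i$ is $\Delta$-integral, and there are $l-3\ge m-4d$ such indices.
\end{proof}

We turn to integers in orbits. A point is \emph{exceptional} for $f$ if its grand orbit is finite, and $\infty$ is exceptional exactly when $f^2$ is a polynomial. If $z$ is not exceptional, then $|f^{-4}(z)|\ge3$ by \cite[Proposition 3.44]{ADS}. Good reduction of the set $\Delta$ below does not imply good reduction of $f$, and minimality is used to make up for this.

\begin{prop}\label{prop:integral}
Suppose that $f^2$ is not a polynomial, and let $\Delta=f^{-12}(\infty)$. Let $v$ be a place of residue characteristic greater than $d$ at which $f$ is minimal and $\Delta$ has good reduction. If $x\in\PP^1(K)$ and $|f^{12}(x)|_v\le1$, then $\Delta\cup\{x\}$ has good reduction at $v$.
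\end{prop}

\begin{proof}
Let $\zeta_0\in\PGL_2(K_v)\zeta_G$ separate $\Delta$. Put $\zeta_i=f^i(\zeta_0)$ and $\Delta_i=f^{-(12-i)}(\infty)$. For $1\le i\le8$ we have $|\Delta_i|\ge3$, and Lemma \ref{lem:three} applies to $f^i$ and any three points of $\Delta_i$. It shows that $\zeta_i$ separates $\Delta_i$, and that $f$ is totally ramified at $\zeta_0,\dots,\zeta_7$. Suppose, for a contradiction, that $x$ lies in the same residue disk at $\zeta_0$ as a point $a\in\Delta$.

First assume $\zeta_1=\zeta_0$. Then $\res_f(\zeta_0)=0$, so $\res_f(\zeta_G)=0$ by minimality. By Lemma \ref{lem:segment}(a) there cannot be two totally ramified fixed points of type II, so $\zeta_0=\zeta_G$. But then $f^{12}(x)$ is congruent to $f^{12}(a)=\infty$, contrary to the hypothesis.

Now assume $\zeta_1\ne\zeta_0$. By Lemma \ref{lem:segment}(b), the points $\zeta_0,\dots,\zeta_7$ lie on a segment. Let $\tau_i$ be their arclength coordinates. By Lemma \ref{lem:segment}(a), $f$ acts on the convex hull of $\zeta_0,\dots,\zeta_6$ as an affine map of slope $\kappa=\pm d$. Thus
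\[
\tau_{i+2}-\tau_i=\kappa^i(1+\kappa)(\tau_1-\tau_0)\qquad(0\le i\le5),
\]
so $\zeta_0,\zeta_2,\zeta_4,\zeta_6$ are distinct and occur in this order. For $i=2,4$, let $D_i^+$ be the residue disk at $\zeta_i$ containing $\zeta_{i+2}$. For $i=2,4,6$, let $D_i^-$ be the one containing $\zeta_{i-2}$. Lemma \ref{lem:segment}(a), applied to $f^2$, gives
\[
f^2(D_2^+)=D_4^+\subset D_2^+,\qquad f^{-2}(D_6^-)=D_4^-,\qquad f^{-2}(D_4^-)=D_2^-.
\]

The points $f^4(x)$ and $f^4(a)$ lie in a common residue disk at $\zeta_4$. If this disk were $D_4^-$, then $f^{-4}(f^6(a))$ would be contained in $\Delta_2\cap D_2^-$, which has at most one point. Then $f^6(a)$, and with it $\infty$, would be exceptional. So the disk is not $D_4^-$, and it is therefore contained in $D_2^+$.

As $D_2^+$ is stable under $f^2$, it contains both $f^{12}(x)$ and $f^{12}(a)=\infty$. The path between these points passes through $\zeta_G$, so $\zeta_G\in D_2^+$. Hence $\zeta_2$ lies on $[\zeta_0,\zeta_G]$. By \eqref{eqn:res},
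\[
\res_f(\zeta_2)=d^2\res_f(\zeta_0)>\res_f(\zeta_0).
\]
Convexity now gives $\res_f(\zeta_G)>\res_f(\zeta_0)$, which contradicts minimality.
\end{proof}

\section{Proof of Theorems \ref{thm:UBC} and \ref{thm:integral}}

\begin{proof}[Proof of Theorem \ref{thm:UBC}]
Let $B'$ be an integer exceeding $B_0(r,e)$ for all $3\le r\le d^3+d^2+2$. We apply Theorem \ref{thm:Siegel} with $S=\emptyset$. By Proposition \ref{prop:cycle}, if $f$ has a cycle of length $n$ in $\PP^1(K)$, then either $n\le4d-4$ or every prime power dividing $n$ is at most $4B'$. In both cases $n$ divides $n_0=(4B'+4d)!$. By Proposition \ref{prop:tail}, every preperiodic point of $\PP^1(K)$ becomes periodic after at most $m_0=B'+4d$ steps. All such points therefore satisfy
\[
f^{m_0+n_0}(x)=f^{m_0}(x).
\]
This equation has at most $d^{m_0+n_0}+d^{m_0}$ solutions in $\PP^1(\overline K)$, a number that depends only on $d$ and $e$.
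\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Let $S'$ be the union of $S$ and the places of residue characteristic at most $d$, so that $|S'|\le|S|+de$. Let $\Delta=f^{-12}(\infty)$, which has between $3$ and $d^{12}$ points. Suppose that $x\in\PP^1(K)$ and $f^{12}(x)\in\OO_{K,S}$. Then $x\notin\Delta$. By Proposition \ref{prop:integral}, $\Delta\cup\{x\}$ has good reduction at every place outside $S'$ where $\Delta$ does. By Theorem \ref{thm:Siegel}, there are at most
\[
2^{|S|+de}\max_{3\le r\le d^{12}}B_0(r,e)
\]
such points $x$. Apart from the first twelve terms, every $S$-integer in a forward orbit equals $f^{12}(x)$ for one of them.
\end{proof}

\end{document}
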